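\documentclass[11pt,a4paper]{scrartcl}

\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\imb}{imb}
\DeclareMathOperator{\tr}{tr}

\title{Approximation Schemes for Vehicle Routing in the Plane with Arbitrary Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In capacitated vehicle routing, $n$ customers must be served from a depot by tours that visit at most $k$ customers each. In the Euclidean plane, polynomial-time approximation schemes (PTAS) are known for small and for very large $k$, and quasi-polynomial schemes are known for all $k$. A PTAS for all $k$ has been sought since the work of Haimovich and Rinnooy Kan (\emph{Mathematics of Operations Research}, 1985).

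We give a deterministic PTAS for the plane that works for every capacity. The same method yields a PTAS for minimizing the longest tour when the number of vehicles is part of the input.

The main step is a dynamic program that describes the traffic through the boundary of a cell with $O(\log n)$ bits, however many vehicles pass. The precision in each cell is tied to the traffic of the optimal solution in that cell, and this traffic also pays for the error.
\end{abstract}

\section{Vehicle Routing and Approximation Schemes}

The capacitated vehicle routing problem (CVRP) is among the oldest problems of operations research~\cite{DR}. In its Euclidean version, we are given a depot, $n$ customers in the plane, and a capacity $k$. We look for tours of minimum total length that start and end at the depot, serve at most $k$ customers each, and together serve all customers. For $k=n$, this is the Euclidean traveling salesperson problem (TSP), which is NP-hard but has a PTAS~\cite{Arora,Mitchell}.

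Arora's scheme~\cite{Arora} cuts the plane recursively into squares and records how the tour crosses their boundaries. This is affordable because a single tour can be modified to cross each boundary only a few times. With capacities, no such modification exists: a square near the depot may have to be crossed by polynomially many vehicles, each with its own load. Recording this traffic is what makes the known schemes for general $k$ superpolynomial.

\subsection{Related Results}

\paragraph{Capacitated routing.}
Haimovich and Rinnooy Kan~\cite{HR} gave a PTAS for $k=O(\log\log n)$. Asano et al.~\cite{AKTT} extended the range to $k=O(\log n/\log\log n)$ and also handled $k=\Omega(n)$. Adamaszek et al.~\cite{ACL} reached $k\le 2^{\log^{\delta}n}$, where $\delta>0$ depends on the accuracy $\eps$.

For arbitrary $k$, Das and Mathieu~\cite{DM} obtained a quasi-polynomial scheme, and Jayaprakash and Salavatipour~\cite{JS} obtained one for doubling metrics. The closest earlier work, and the fastest scheme of which we are aware, is by Sitters~\cite{Sitters}. He reduces CVRP to an uncapacitated problem, namely covering points by a prescribed number of paths with common endpoints, and achieves running-time $n^{f(\eps)\log\log n}$.

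In polynomial time, a ratio slightly below~$2$ follows from the work of Blauth et al.~\cite{BTV}, and a ratio of $1.55$ is known for uniformly random customers~\cite{NZ}. On trees, there is a PTAS for all capacities~\cite{MZ}.

\paragraph{Min-max routing.}
If $v$ vehicles are available and the longest tour is to be minimized, then splitting a near-optimal TSP tour gives a ratio of $2+\eps$~\cite{FHK}. A PTAS is known in the plane for constant $v$~\cite{MM} and on trees for arbitrary $v$~\cite{BP}. We know of none in the plane for arbitrary $v$.

\subsection{Our Contribution}

\paragraph{Approximation schemes.}
We prove that CVRP in the plane has a PTAS with no restriction on the capacity (Theorem~\ref{thm:cvrp}). Table~\ref{tab:results} compares this with the earlier schemes. We also prove that min-max routing in the plane has a PTAS for any number of vehicles (Theorem~\ref{thm:minmax}). Both algorithms are deterministic.

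\begin{table}[t]
\centering
\begin{tabular}{@{}lll@{}}\toprule
 & capacity & running-time\\ \midrule
Haimovich and Rinnooy Kan~\cite{HR} & $O(\log\log n)$ & polynomial\\
Asano et al.~\cite{AKTT} & $O(\log n/\log\log n)$ or $\Omega(n)$ & polynomial\\
Adamaszek et al.~\cite{ACL} & at most $2^{\log^\delta n}$ & polynomial\\
Das and Mathieu~\cite{DM} & arbitrary & $n^{\log^{O(1/\eps)}n}$\\
Sitters~\cite{Sitters} & arbitrary & $n^{f(\eps)\log\log n}$\\ \midrule
Theorem~\ref{thm:cvrp} & arbitrary & polynomial\\ \bottomrule
\end{tabular}
\caption{Algorithms with ratio $1+\eps$ for CVRP in the plane, for fixed $\eps>0$.}
\label{tab:results}
\end{table}

\paragraph{Method.}
We first sort the tours into constantly many types according to their rough shape. It suffices to control the total load of each type, since overloaded tours can be repaired by cheap exchanges within their type (Section~\ref{sec:routing}). What remains is to cover the customers by constantly many bundles of paths (Section~\ref{sec:cover}).

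Our accounting for this step resembles the smoothed analysis of 2-opt by K\"unnemann, Manthey, and Veenstra~\cite{KMV}. They observe that a worst-case bound for the algorithm, divided by a separate bound for the optimum, loses too much. They therefore compare the two cell by cell on the same instance, distinguishing sparse from heavy cells.

We face the same difficulty when we round the numbers of paths that pass through the $\Theta(\log n)$ portals of a square. A rounding unit fixed in advance is either too fine to keep the table small for heavy squares or too coarse for sparse ones. Rounding each number separately to a power of $1+\eps$ still leaves $n^{\Theta(\log\log n)}$ possibilities. Instead, if the optimum crosses the boundary of a square $F$ times, we round the \emph{partial sums} along the boundary to multiples of about $F/\log n$. This leaves a constant number of bits per portal, and the error is charged to the same $F$ crossings.

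Several other ingredients have precedents. Shifted dissections, portals, and non-crossing patterns are due to Arora~\cite{Arora}. Splitting the customers by their distance from the depot is used in~\cite{ACL,MZ}. Trading capacities for bundles of uncapacitated paths is the idea of Sitters~\cite{Sitters}; we give our own reduction, which uses several bundles at once. Cohen-Addad~\cite{CA} compresses portal counts to obtain a PTAS for capacitated $k$-median in the plane. Our proofs do not rely on any theorem from these papers.

\section{Routing Problems and Path Covers}

\subsection{Routing Problems}

Let $X$ be a multiset of $n\ge2$ customers in $\mathbb R^2$, and let the depot $o$ be the origin. We write $\|\cdot\|$ for the Euclidean norm and compute in the real RAM model. A \emph{tour} is a closed polygonal path from $o$ through some customers, and its \emph{load} is the number of these customers. A \emph{solution} is a set of tours that serves every customer exactly once.

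In CVRP, all loads must be at most $k$, and the total length is minimized. In \emph{min-max routing}, there may be at most $v$ tours, and the largest length is minimized. Both $k$ and $v$ are part of the input, and $\OPT$ denotes the optimal value. We discard customers located at $o$ and tours of load $0$.

\subsection{Path Covers}

An instance of the \emph{path cover problem} consists of $X$ and at most $Q$ \emph{colors}. A color $c$ has a source $a_c$, a sink $b_c$, a multiplicity $m_c\in\{1,\dots,n\}$, and a set $X_c\subseteq X$ of admissible customers. We allow $a_c=b_c$.

A \emph{cover} gives every customer a color for which it is admissible. In addition, it contains, for every color $c$, exactly $m_c$ polygonal paths from $a_c$ to $b_c$. The inner vertices of these paths are the customers of color $c$, each occurring once. The \emph{load} $n_c$ is the number of customers of color $c$, and the \emph{length} $\ell_c$ is the total length of the $m_c$ paths. Individual paths are not constrained. Note that color $c$ has $n_c+m_c\le 2n$ edges.

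\section{Approximation of Path Covers}
\label{sec:cover}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:cover}
Fix $Q\in\mathbb N$, $R>0$, and $\eta\in(0,1]$. Given an instance with at most $Q$ colors whose customers, sources, and sinks lie in $[-R,R]^2$, we can compute in polynomial time a list of covers with the following property. For every cover with loads $n_c$ and lengths $\ell_c$, the list contains a cover in which every color $c$ has load $n_c$ and length at most $(1+\eta)\ell_c+\eta$.
\end{theorem}

Throughout this section, hidden constants may depend on $Q$, $R$, and $\eta$.

\subsection{Technical Preparation}

\paragraph{Tiles.}
We move all customers, sources, and sinks to nearest points of a square lattice of spacing $\eta/(12n)$. Customers that land on the same point remain distinct. Making or undoing this move changes each $\ell_c$ by at most $\eta/3$. Since $(1+\eta)(\ell_c+\eta/3)+\eta/3\le(1+\eta)\ell_c+\eta$, it suffices to achieve lengths $(1+\eta)\ell_c$ for the moved points.

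A \emph{tile} is a unit square with integer corners. After scaling and translating, all our points are centers of tiles in $[0,L]^2$, where $L=O(n)$ is a power of two. We set
\[
 G=\lceil 4/\eta\rceil,\qquad H=1+\log_2L,\qquad P=G\cdot\Bigl\lceil \frac{88HQ}{\eta G}\Bigr\rceil=O(\log n).
\]

The \emph{gates} of a tile $T$ are the $4G$ points at spacing $1/G$ along its boundary, including the corners. A \emph{chord} of $T$ is a segment each of whose endpoints is a gate or the center of $T$. Subdividing the chords where they meet yields a plane graph $N(T)$ of constant size, in which every chord is a path.

\paragraph{Squares and portals.}
For a shift $z\in\{0,\dots,L-1\}$, the \emph{root} is the square $[-z,2L-z]^2$. We split it recursively into four equal \emph{children} until we reach tiles. From now on, a \emph{square} is a square of this dissection, and $s(S)$ is the side length of $S$.

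The \emph{portals} of $S$ are the $4P$ points at spacing $s(S)/P$ along its boundary, including the corners. We denote their set by $\Pi(S)$. Every portal of $S$ is a portal of a child of $S$, unless $S$ is a tile. Every gate of a tile is a portal of that tile, since $G$ divides $P$.

A partition of $\Pi(S)$ is \emph{non-crossing} if there are no portals $p_1,p_2,p_3,p_4$, in this cyclic order, with $p_1,p_3$ in one block and $p_2,p_4$ in another. We need three standard facts. There are at most $4^{4P}$ non-crossing partitions. The components of a plane graph drawn in $S$ induce a non-crossing partition. Conversely, every non-crossing partition is induced by a plane graph in $S$ that meets the boundary of $S$ only in portals.

\paragraph{Imbalance and transport.}
A \emph{multigraph} $D$ has points of the plane as vertices and directed straight segments as arcs. Connectivity ignores directions, and every point is connected to itself. The \emph{imbalance} $\imb(D)$ maps each point to its indegree minus its outdegree. Thus the paths of color $c$ have imbalance
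\[
 d_c=m_c\cdot(\one_{b_c}-\one_{a_c}).
\]
We write $d_c^S$ for the restriction of $d_c$ to a square $S$.

Let $f$ be an integer function of finite support whose values sum to $0$. We define $\tr(f)$ as the least total Manhattan length of a multigraph with imbalance $f$. Then $\tr(-f)=\tr(f)$ and $\tr(f+f')\le\tr(f)+\tr(f')$. An optimal multigraph is found by solving a transportation problem on the support of $f$, and its Euclidean length is at most $\tr(f)$. If $f$ is supported on portals, then $\tr(f)$ is a multiple of $1/P$.

\subsection{Crossings of the Reference Cover}

We fix an arbitrary cover with loads $n_c$ and lengths $\ell_c$ and call it the \emph{reference}. It is used only in the analysis.

Each of its edges joins two centers. It runs through a sequence of tiles that is monotone in both coordinates and in which consecutive tiles share a side. (Where the edge passes through a corner, we insert one of the two intermediate tiles.) We call each passage from one tile to the next a \emph{crossing}. We move every crossing to a nearest gate on the shared side. The resulting \emph{rerouted} paths consist of chords, and each chord is attributed to the tile from which it arose. We use the same letter for a crossing and for its gate.

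An edge with displacement $(\Delta_1,\Delta_2)$ has $|\Delta_1|+|\Delta_2|$ crossings. Hence color $c$ has at most $2\ell_c$ crossings. Moving a crossing adds at most $1/G$ to the length, so
\begin{equation}\label{eq:reroute}
 \text{the rerouted paths of color $c$ have length at most }(1+2/G)\,\ell_c .
\end{equation}

Let $F_c(S)$ be the number of crossings of color $c$ that enter or leave the square $S$. By monotonicity, an edge contributes at most one chord to each tile, and it enters and leaves each square at most once. Thus color $c$ uses each edge of $N(T)$ at most $2n$ times, and $F_c(S)\le4n$. For the root, $F_c(S)=0$.

\begin{lemma}\label{lem:shift}
There is a shift $z$ such that $\sum_S s(S)F_c(S)\le 4HQ\,\ell_c$ holds for all colors $c$.
\end{lemma}

\begin{proof}
Choose $z$ uniformly at random, and let $W_c=\sum_S s(S)F_c(S)$. Consider a crossing and one of the $H$ side lengths $s\in\{1,2,4,\dots,L\}$. The line through the shared side of the crossing bounds squares of side length $s$ with probability $1/s$. In this case, the crossing is counted for two such squares. Hence $\mathbb E(W_c)\le 2H\cdot2\ell_c$.

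If $\ell_c=0$, then $W_c=0$. The sum of $W_c/\ell_c$ over the remaining colors has expectation at most $4HQ$. Any $z$ for which this sum does not exceed its expectation has the required property.
\end{proof}

For a crossing $x$ through a vertical side, let $\pi_s(x)$ be obtained from $x$ by rounding its second coordinate down to $-z+(s/P)\Z$. For a horizontal side, we round the first coordinate instead. If $x$ enters or leaves a square $S$ of side length $s$, then $\pi_s(x)$ is a portal of $S$ at distance at most $s/P$ from $x$. We have $\pi_1(x)=x$. For $s\ge2$, the points $\pi_{s/2}(x)$ and $\pi_s(x)$ coincide or lie at distance $s/(2P)$ on the same side of $S$.

Finally, we define the \emph{boundary flow}
\[
 e_c(S)=\sum_{x\text{ leaves }S}\one_x\;-\sum_{x\text{ enters }S}\one_x ,
\]
where the sums range over crossings of color $c$. The chords of color $c$ in the tiles of $S$ have imbalance $d_c^S+e_c(S)$. Crossings between siblings cancel, so a square $S$ with children $S_1,\dots,S_4$ satisfies
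\begin{equation}\label{eq:additive}
 e_c(S)=e_c(S_1)+\dots+e_c(S_4).
\end{equation}

\subsection{Sparse and Heavy Squares}

There are too many possible boundary flows to list them all, and we replace them by members of a small family. Let $S$ be a square that is not a tile, and let $p_1,\dots,p_{4P}$ be its portals in cyclic order. An integer function $e$ on $\Pi(S)$ is \emph{coarse} for color $c$ if the values of $e+d_c^S$ sum to $0$ and there is a \emph{unit} $q\in\{1,\dots,4n\}$ such that
\[
 q\text{ divides }e(p_j)\text{ for all }j<4P
 \qquad\text{and}\qquad
 \sum_{j<4P}|e(p_j)|\le5Pq .
\]

\begin{lemma}\label{lem:count}
For each square and color, there are at most $4n\cdot2^{13P}$ coarse functions.
\end{lemma}

\begin{proof}
There are $4n$ units. The numbers $|e(p_j)|/q$ for $j<4P$ are $4P-1$ non-negative integers of sum at most $5P$, which leaves $\binom{9P-1}{4P-1}\le2^{9P}$ choices. There are at most $2^{4P}$ choices for the signs. The last value $e(p_{4P})$ is determined by the others.
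\end{proof}

We call $S$ \emph{sparse} for $c$ if $F_c(S)\le P$ and \emph{heavy} otherwise. In a sparse square, we keep the exact counts at the portals. In a heavy square, we let the unit grow with the traffic. In both cases, the error is proportional to the contribution of $S$ to the sum in Lemma~\ref{lem:shift}.

\begin{lemma}\label{lem:round}
For every square $S$ that is not a tile and every color $c$, there is a coarse function $\bar e_c(S)$ with
\[
 \tr\bigl(\bar e_c(S)-e_c(S)\bigr)\le\frac{5\,s(S)F_c(S)}{P}.
\]
\end{lemma}

\begin{proof}
Write $s=s(S)$ and $F=F_c(S)$. If $F=0$, we take the zero function. Otherwise, we move every crossing $x$ to $\pi_s(x)$. This gives a function $e'$ on $\Pi(S)$ with $\sum_j|e'(p_j)|\le F$ and $\tr(e'-e_c(S))\le sF/P$.

Let $q=\lceil F/P\rceil$, so that $1\le q\le4n$. For $0<j<4P$, let $r_j\in\{0,\dots,q-1\}$ be the remainder of $e'(p_1)+\dots+e'(p_j)$ modulo $q$. Let $r_0=r_{4P}=0$, and define
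\[
 \bar e(p_j)=e'(p_j)-r_j+r_{j-1}.
\]
The sum of all values is unchanged. For $j<4P$, the $j$-th partial sum of $\bar e$ is divisible by $q$, and hence so is $\bar e(p_j)$. Moreover, $|\bar e(p_j)|\le|e'(p_j)|+q$, which gives
\[
 \sum_{j<4P}|\bar e(p_j)|\le F+4Pq\le5Pq.
\]
Thus $\bar e$ is coarse.

The multigraph with $r_j$ arcs from $p_{j+1}$ to $p_j$, for all $0<j<4P$, has imbalance $e'-\bar e$. Since $r_j\le q-1<F/P$, its Manhattan length is at most $4P\cdot(F/P)\cdot(s/P)=4sF/P$. The lemma follows by adding the two errors.
\end{proof}

For a tile $T$, we do not round and set $\bar e_c(T)=e_c(T)$.

\subsection{Dynamic Program}

We run the following procedure for every shift $z$. It computes a table for each square, starting with the tiles. An \emph{entry} for $S$ specifies, for every color $c$, a tuple $(e,\cP,M,u,\lambda)$. Here, $e$ is an integer function on $\Pi(S)$, and $\cP$ is a partition of $\Pi(S)\cup(\{a_c\}\cap S)$. The set $M\subseteq\Pi(S)$ contains the \emph{marked} portals, $u\le n$ is a load, and the \emph{cost} $\lambda$ is a multiple of $1/P$. Entries in which some cost exceeds $8nL$ are discarded.

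With each entry, we store one \emph{witness}. It consists of an admissible coloring of the customers in $S$ and, for every color $c$, a multigraph $D$ with the following properties.
\begin{enumerate}[label=(W\arabic*)]
\item $\imb(D)=d_c^S+e$.
\item Any two points in the same block of $\cP$ are connected in $D$.
\item Every customer of color $c$ in $S$ is connected in $D$ to $a_c$ or to a portal in $M$.
\item Exactly $u$ customers in $S$ have color $c$, and the length of $D$ is at most $\lambda$.
\end{enumerate}

\paragraph{Tiles.}
For a tile $T$, we first compute all load vectors that arise from admissible colorings of its customers, together with one coloring for each. This is done by adding the customers one at a time.

We then try every such load vector together with, for each color $c$, every set $M$ of gates and every multigraph $D$ that uses each edge of $N(T)$ at most $2n$ times in each direction. We require that $e=\imb(D)-d_c^T$ is supported on gates and that (W3) holds. The partition $\cP$ is the one induced by the components of $D$. The cost $\lambda$ is the length of $D$, rounded up to a multiple of $1/P$.

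\paragraph{Larger squares.}
Let $S$ have side length $s$ and children $S_1,\dots,S_4$. The portals of the children divide the boundary of $S$ into $8P$ segments of length $s/(2P)$, which we call \emph{links}. We try every choice of one entry for each child. For a color $c$, let $(e_i,\cP_i,M_i,u_i,\lambda_i)$ be the tuple of $S_i$. For every color, we also try every coarse function $e$, every set $M\subseteq\Pi(S)$, and every set $B$ of links.

Let $\cJ$ be the finest partition of $\bigcup_i\Pi(S_i)\cup(\{a_c\}\cap S)$ that keeps every block of every $\cP_i$ together and also keeps the two endpoints of every link in $B$ together. We \emph{accept} the choice if, for all colors, every portal in $M_1\cup\dots\cup M_4$ shares its block of $\cJ$ with $a_c$ or with a portal in $M$. In the new entry, $\cP$ is the restriction of $\cJ$, and
\begin{equation}\label{eq:cost}
 u=\sum_iu_i,\qquad
 \lambda=\sum_i\lambda_i+\frac{|B|\,s}{P}+\tr\Bigl(e-\sum_ie_i\Bigr).
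\end{equation}
The argument of $\tr$ sums to $0$ because $e$ is coarse and the children satisfy (W1).

The witness is the union of the four witnesses, the links in $B$ taken once in each direction, and an optimal multigraph for $\tr(e-\sum_ie_i)$. Properties (W1), (W2), and (W4) hold by construction, and (W3) follows from acceptance. The transport arcs are never used to certify connectivity, so it does not matter where they run.

\paragraph{Output.}
We call an entry of the root \emph{complete} if $e=0$ and $M=\emptyset$ for all colors. The algorithm outputs one cover for each complete entry, obtained as follows.

\begin{lemma}\label{lem:sound}
The witness of a complete entry can be converted in polynomial time into a cover in which every color has load $u$ and length at most $\lambda$.
\end{lemma}

\begin{proof}
Fix a color $c$, and consider the component of $a_c$ in $D$. By (W3), it contains all customers of color $c$. The imbalances in a component sum to $0$, so by (W1) it also contains $b_c$. Adding $m_c$ auxiliary arcs from $b_c$ to $a_c$ makes the component Eulerian; these arcs are loops if $a_c=b_c$. Deleting them from an Euler tour leaves $m_c$ walks from $a_c$ to $b_c$, possibly trivial ones, which together visit all customers of color $c$. We assign each of these customers to one visit and shortcut all other inner vertices.
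\end{proof}

\begin{lemma}\label{lem:time}
The dynamic program runs in polynomial time.
\end{lemma}

\begin{proof}
We first show by induction that all partitions are non-crossing on the portals. For a tile, this holds because $N(T)$ is a plane graph.

For a larger square $S$, represent each $\cP_i$ by a plane graph in $S_i$ that meets the boundary of $S_i$ only in portals. These four graphs and the links in $B$ meet only in portals, so they form a plane graph in $S$. The source $a_c$ lies in at most one child and therefore does not join any blocks. Hence the components of this graph induce $\cJ$ on the portals, and $\cP$ is non-crossing. Including the position of $a_c$, there are at most $(4P+1)4^{4P}$ possibilities for $\cP$.

For a tile, we try polynomially many choices, since $N(T)$ has constant size and there are at most $(n+1)^Q$ load vectors. For a larger square, Lemma~\ref{lem:count} shows that each color has at most
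\[
 4n2^{13P}\cdot(4P+1)4^{4P}\cdot2^{4P}\cdot(n+1)\cdot(8nLP+1)
\]
tuples. This is polynomial because $P=O(\log n)$. There are at most $Q$ colors, so all tables have polynomial size, and the number of choices tried for a square is polynomial as well. Finally, there are $O(L^2)$ squares and $L$ shifts.
\end{proof}

\subsection{Total Cost of the Reference Entry}

It remains to show that the tables contain entries that follow the reference.

\begin{lemma}\label{lem:complete}
For the shift of Lemma~\ref{lem:shift}, the root has a complete entry in which every color $c$ has load $n_c$ and cost at most $(1+\eta)\ell_c$.
\end{lemma}

\begin{proof}
We specify an entry for every square $S$, from the bottom up. Let $s=s(S)$. For color $c$, we choose $e=\bar e_c(S)$, and we mark the portals $\pi_s(x)$ for all crossings $x$ of color $c$ that enter $S$.

If $S$ is a tile, we use the load vector of the reference and the chords of the rerouted paths. Otherwise, we use the entries specified for the children. For every crossing $x$ of color $c$ that enters or leaves $S$, we put the link between $\pi_{s/2}(x)$ and $\pi_s(x)$ into $B$, provided that these points differ. Thus $|B|\le F_c(S)$. The root has no crossings, so its entry is complete and has loads $n_c$. We have to check that these choices are accepted and to bound their cost.

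\emph{Acceptance.} A \emph{piece} in $S$ is a maximal part of a rerouted path that runs in tiles of $S$. If the piece begins its path, then its \emph{start} is $a_c$. Otherwise, it begins with a crossing $x$ that enters $S$, and its start is $\pi_s(x)$. The marked portals are exactly the starts of the second kind. We maintain the following invariant:
\begin{quote}
If a piece in $S$ ends with a crossing $y$ that leaves $S$, then its start and $\pi_s(y)$ lie in the same block of $\cP$.
\end{quote}
In a tile, a piece is a walk in $D$. This gives the invariant. It also gives (W3), because every customer lies on a piece of its color.

In a larger square, a piece $\omega$ is a concatenation of pieces $\omega_1,\dots,\omega_r$ in the children. If $y$ is the crossing between $\omega_j$ and $\omega_{j+1}$, then $\pi_{s/2}(y)$ is the start of $\omega_{j+1}$. By the invariant for the children, the starts of $\omega_1,\dots,\omega_r$ therefore lie in one block of $\cJ$. If $\omega$ leaves $S$ through a crossing $y$, then this block also contains $\pi_{s/2}(y)$ and, by the choice of $B$, the portal $\pi_s(y)$. Again by the choice of $B$, it contains the start of $\omega$. This proves the invariant for $S$.

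Every marked portal of a child is the start of such an $\omega_j$ for some piece $\omega$ in $S$. It thus shares a block with the start of $\omega$, which is $a_c$ or a marked portal of $S$. Hence the choice is accepted.

\emph{Cost.} By~\eqref{eq:reroute}, the multigraphs in the tiles have total length at most $(1+2/G)\ell_c$. A tile $T$ with $F_c(T)=0$ contains no arc of color $c$. Thus rounding up the length in $T$ adds at most $F_c(T)/P$.

In a larger square $S$, the links cost at most $s(S)F_c(S)/P$. By~\eqref{eq:additive}, the transport term in~\eqref{eq:cost} is at most
\[
 \tr\bigl(\bar e_c(S)-e_c(S)\bigr)+\sum_{i=1}^4\tr\bigl(\bar e_c(S_i)-e_c(S_i)\bigr).
\]
When we sum over all squares, each square occurs at most twice on the right, once for itself and once as a child. By Lemmas~\ref{lem:round} and~\ref{lem:shift}, the cost at the root is at most
\[
 \Bigl(1+\frac2G\Bigr)\ell_c+\frac{11}{P}\sum_Ss(S)F_c(S)
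 \le\Bigl(1+\frac2G+\frac{44HQ}{P}\Bigr)\ell_c\le(1+\eta)\ell_c .
\]
Since $\ell_c\le 2n\cdot2L$, this is at most $8nL$. Costs only grow towards the root, so none of our entries is discarded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
The list consists of the covers from Lemma~\ref{lem:sound}, taken over all shifts and all complete entries. It is computed in polynomial time by Lemma~\ref{lem:time}. The reference was arbitrary, so Lemma~\ref{lem:complete} gives the guarantee.
\end{proof}

\section{Approximation of Vehicle Routing}
\label{sec:routing}

In this section, $\eps$ is fixed, and $1/\eps\ge2$ is an integer.

\subsection{Types of Tours}

We first consider tours whose length is bounded by a constant $\Lambda\ge1$. Let $h=\lceil\Lambda/\eps\rceil$ and $\gamma=\eps/h$. The \emph{waypoints} are the points of $\gamma\Z^2$ in $[-\Lambda,\Lambda]^2$. A \emph{type} is a sequence $\tau=(w_0,\dots,w_h)$ of waypoints with $w_0=w_h=o$ and $\|w_i-w_{i-1}\|\le3\eps$ for all $i$. The number of types depends only on $\Lambda$ and $\eps$.

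A \emph{route} of type $\tau$ consists of $h$ \emph{legs}. The $i$-th leg is a polygonal path from $w_{i-1}$ to $w_i$ that stays in the disc of radius $3\eps$ around $w_{i-1}$. Every customer served by the route is assigned to one vertex of one leg. Shortcutting turns a route into a tour without increasing its length. A \emph{route system} is a collection of routes that serves every customer exactly once.

\begin{lemma}\label{lem:types}
For fixed $\Lambda$ and $\eps$ and customers in $[-\Lambda,\Lambda]^2$, we can compute in polynomial time a list of route systems with the following property. Take any solution whose tours have length at most $\Lambda$. Then its tours can be assigned types such that one system in the list satisfies the following for every type $\tau$. If $m_\tau$ tours of total length $Z_\tau$ are assigned to $\tau$, then the system has $m_\tau$ routes of type $\tau$. These have the same total load as the $m_\tau$ tours, and their total length is at most
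\[
 (1+\eps)Z_\tau+4\eps m_\tau .
\]
\end{lemma}

\begin{proof}
We try all vectors $(m_\tau)$ with entries in $\{0,\dots,n\}$. For every type $\tau=(w_0,\dots,w_h)$ with $m_\tau\ge1$ and every $i\in\{1,\dots,h\}$, we create a color $(\tau,i)$. It has source $w_{i-1}$, sink $w_i$, and multiplicity $m_\tau$. Its admissible customers are those within distance $3\eps$ of $w_{i-1}$. We apply Theorem~\ref{thm:cover} with $R=\Lambda$ and $\eta=\eps/h$. Since discs are convex, every path of color $(\tau,i)$ is a valid $i$-th leg. Thus every cover yields a route system by joining the paths of each type arbitrarily into $m_\tau$ routes.

Now consider a tour of length at most $\Lambda$. Divide it into $h$ parts of equal length, which is at most $\eps$, and assign each of its customers to one part that contains it. Let $w_i$ be a waypoint within distance $\gamma$ of the $i$-th division point, with $w_0=w_h=o$. Such waypoints exist because the tour stays within distance $\Lambda/2$ of $o$.

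Replace the $i$-th part by the path from $w_{i-1}$ through its customers to $w_i$. All vertices of this path are within distance $\eps+2\gamma\le3\eps$ of $w_{i-1}$. We obtain a route that is at most $2h\gamma=2\eps$ longer than the tour, and we assign its type to the tour.

Doing this for all tours gives a cover for one of the vectors $(m_\tau)$. By Theorem~\ref{thm:cover}, the list contains a system with the same loads whose routes of type $\tau$, for $m_\tau\ge1$, have total length at most
\[
 (1+\eta)(Z_\tau+2\eps m_\tau)+h\eta\le(1+\eps)Z_\tau+4\eps m_\tau.\qedhere
\]
\end{proof}

\subsection{Balancing Routes of the Same Type}

Lemma~\ref{lem:types} controls only the totals for each type, and a single route may be far too heavy or too long. The next lemma repairs this. Although a route has many legs, one exchange per route suffices.

\begin{lemma}\label{lem:balance}
Given $m$ routes of the same type, we can compute in polynomial time $m$ routes that serve the same customers and satisfy either one of the following guarantees.
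\begin{enumerate}[label=(\arabic*)]
\item If the total load is at most $km$ for an integer $k$, then every new route has load at most $k$, and the total length grows by at most $6\eps m$.
\item If the total length is at most $\mu m$, then every new route has length at most $\mu+6\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the \emph{weight} $\omega$ be the load in case~(1) and the length in case~(2). Let $\kappa=k$ in case~(1) and $\kappa=\mu+3\eps$ in case~(2). If no route has weight above $\kappa$, we are done. Otherwise, there are routes $A$ and $B$ with $\omega(B)\le\kappa<\omega(A)$, because the average weight is at most $\kappa$. Denote their legs by $A_1,\dots,A_h$ and $B_1,\dots,B_h$.

Let $C_i$ be the route with legs $A_1,\dots,A_i,B_{i+1},\dots,B_h$. Since $C_0=B$ and $C_h=A$, there is an $i$ with $\omega(C_{i-1})\le\kappa<\omega(C_i)$. The number $t=\kappa-\omega(C_{i-1})$ satisfies
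\[
 0\le t<\omega(A_i)-\omega(B_i)\le\omega(A_i).
\]
Hence we can split $A_i$ at a point $y$ into an initial part of weight $t$ and a remainder. We form two new routes:
\begin{itemize}
\item $B'$ starts with $A_1,\dots,A_{i-1}$. Its $i$-th leg follows the initial part of $A_i$, returns from $y$ to $w_{i-1}$, and then follows $B_i$. It ends with $B_{i+1},\dots,B_h$.
\item $A'$ starts with $B_1,\dots,B_{i-1}$. Its $i$-th leg goes from $w_{i-1}$ straight to $y$ and then follows the remainder of $A_i$. It ends with $A_{i+1},\dots,A_h$.
\end{itemize}
Both are routes of the same type as before. Each contains one new segment, of length at most $3\eps$. We set $B'$ aside and continue with the other $m-1$ routes.

In case~(1), the load of $B'$ is exactly $k$, so the other routes have total load at most $k(m-1)$. The total length has grown by at most $6\eps$.

In case~(2), the length of $B'$ is at most $\kappa+3\eps=\mu+6\eps$. The other routes have total length at most $\mu m-\kappa+3\eps=\mu(m-1)$.

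In both cases, the claim follows by induction on $m$.
\end{proof}

\subsection{Capacitated Routing}

To apply Lemma~\ref{lem:types}, we need tours whose lengths differ by at most a constant factor. Let $\Delta=3^{1/\eps}$. For $\theta>0$ and $j\in\Z$, let $X_j^\theta$ be the \emph{ring} of customers $x$ with $\theta\Delta^j\le\|x\|<\theta\Delta^{j+1}$. We write $\OPT(Y)$ for the optimal value of CVRP with customers $Y$.

\begin{lemma}\label{lem:rings}
There is a $\theta\in\{\|x\|\mid x\in X\}$ with $\sum_j\OPT(X_j^\theta)\le(1+2\eps)\OPT(X)$.
\end{lemma}

\begin{proof}
Let $\theta=\Delta^U$, where $U$ is uniform in $[0,1)$. Consider consecutive customers $x$ and $y$ on a tour of an optimal solution, with $\|x\|\le\|y\|$. They lie in different rings with probability at most
\[
 \frac{\ln(\|y\|/\|x\|)}{\ln\Delta}\le\eps\cdot\frac{\|y\|-\|x\|}{\|x\|}\le\eps\cdot\frac{\|x-y\|}{\|x\|}.
\]
If they do, we replace the edge between them by a detour through $o$, which splits the tour. This adds $\|x\|+\|y\|-\|x-y\|\le2\|x\|$ to the length. The expected increase is thus at most $2\eps\|x-y\|$ for this edge and at most $2\eps\OPT(X)$ in total. Afterwards, every tour serves a single ring.

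Hence some $\theta$ satisfies the inequality. The partition into rings does not change if we increase $\theta$ to the next number of the form $\|x\|\Delta^i$ with $x\in X$ and $i\in\Z$, and then divide it by $\Delta^i$.
\end{proof}

\begin{lemma}\label{lem:short}
Suppose that $1\le\|x\|\le\Delta$ for all customers $x$, and let $\Lambda=\Delta/\eps+2\Delta$. Then there is a feasible solution of total length at most $(1+2\eps)\OPT$ in which every tour has a length between $2$ and $\Lambda$.
\end{lemma}

\begin{proof}
Cut every tour of an optimal solution after each stretch of length $\Delta/\eps$, and connect both sides of every cut to $o$. The tours stay in the disc of radius $\Delta$, so each cut costs at most $2\Delta$. There are at most $\eps\OPT/\Delta$ cuts. Now shortcut the cut points and drop tours without customers. Every remaining tour visits a customer and thus has length at least $2$.
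\end{proof}

\begin{theorem}\label{thm:cvrp}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm that computes a $(1+\eps)$-approximation for CVRP in the Euclidean plane, where the capacity is part of the input.
\end{theorem}

\begin{proof}
We try all $\theta$ from Lemma~\ref{lem:rings}, solve the at most $n$ non-empty rings separately, and return the best combined solution. A ring with a single customer is trivial. We scale every other ring so that $1\le\|x\|\le\Delta$ for all its customers, and we compute the list of Lemma~\ref{lem:types} for $\Lambda=\Delta/\eps+2\Delta$.

We keep those systems in which, for every type, the total load is at most $k$ times the number of routes. To each of them, we apply Lemma~\ref{lem:balance}(1) type by type. All results are feasible, and we take the shortest.

Let $Z$ be the length of the solution from Lemma~\ref{lem:short} for this ring, and let $m\le Z/2$ be its number of tours. The system that Lemma~\ref{lem:types} provides for this solution is kept. After balancing, its length is at most
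\[
 (1+\eps)Z+4\eps m+6\eps m\le(1+6\eps)Z .
\]
Altogether, we obtain a ratio of $(1+2\eps)^2(1+6\eps)$. Running the algorithm with a suitably smaller $\eps$ proves the theorem.
\end{proof}

\subsection{Min-Max Routing}

Here the objective itself bounds the lengths of the tours, so no rings are needed.

\begin{theorem}\label{thm:minmax}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm that computes a $(1+\eps)$-approximation for min-max routing in the Euclidean plane, where the number of vehicles is part of the input.
\end{theorem}

\begin{proof}
Let $r=\max_{x\in X}\|x\|$. Then $2r\le\OPT\le2rn$. By trying $O(\log n)$ scalings, all with $r\le1/2$, we may assume that $1/(1+\eps)\le\OPT\le1$.

We compute the list of Lemma~\ref{lem:types} for $\Lambda=1$ and keep the systems with at most $v$ routes. To each type of each system, we apply Lemma~\ref{lem:balance}(2), with $\mu$ equal to the average length of its routes. We return the best result.

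For an optimal solution, we have $Z_\tau\le m_\tau$ for all $\tau$. In the corresponding system, the routes of every type thus have average length at most $1+5\eps$. After balancing, every route has length at most $1+11\eps\le(1+11\eps)(1+\eps)\OPT$. Again, it remains to decrease $\eps$.
\end{proof}

\section{Concluding Remarks}

\paragraph{Running-time.}
The degree of our polynomial grows with the number of types, which is doubly exponential in $1/\eps$ for CVRP. The schemes are therefore not practical. We do not know whether a running-time of $f(\eps)\cdot n^{O(1)}$ can be achieved. In our dynamic program, each of the $\Theta(\log n)$ levels may contribute an error, which forces $\Theta(\log n)$ portals per side. An efficient scheme would seem to need an argument that most levels contribute much less.

\paragraph{Higher dimensions.}
Section~\ref{sec:routing} does not depend on the dimension in an essential way, but Section~\ref{sec:cover} does. In dimension $d$, a cube needs $\Theta(\log^{d-1}n)$ portals for the same accuracy. Even a constant number of bits per portal is then too much for $d\ge3$. Our method leaves open whether CVRP with arbitrary capacity has a PTAS in three dimensions.

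\paragraph{Other variants.}
Lemma~\ref{lem:balance} uses that a load can be split at any integer. This is necessary in some form, because customers with unsplittable demands of different sizes encode bin packing. A more promising direction is routing with many depots in which every vehicle must return to its own depot. There, tours of very different lengths compete for the same customers, and the argument of Lemma~\ref{lem:rings} no longer separates them.

\end{document}
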